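\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\diver}{div}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\title{\bfseries Isolated singularities of the quasilinear Lane--Emden equation: the optimal range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1<p<n$. We determine all exponents $q>n(p-1)/(n-p)$ for which every nonnegative solution of
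\[
-\Delta_pu=u^q\quad\text{in }B_1\setminus\{0\}
\]
with a nonremovable isolated singularity is asymptotic to the explicit solution $K|x|^{-p/(q+1-p)}$. This happens if and only if $q$ differs from the Sobolev exponent of dimension $n$ and lies below the Sobolev exponent of dimension $n-1$. No symmetry, growth, energy or stability condition is imposed. The result extends a theorem of Xu and Yang beyond the Sobolev exponent, and for $p=2$ it removes, in this range, the upper bound assumed by Bidaut-V\'eron and V\'eron. The main tool is a quantitative Steiner estimate for the singular solution itself, which forces its blow-up limits to be radial.
\end{abstract}

\section{Introduction}
We consider nonnegative solutions of
\begin{equation}\label{eq:main}
 -\Delta_pu=u^q\quad\text{in }B_1\setminus\{0\},
\end{equation}
where $\Delta_pu=\diver(|\nabla u|^{p-2}\nabla u)$, $1<p<n$, $B_1$ is the unit ball of $\R^n$, and $q$ exceeds the Serrin exponent $n(p-1)/(n-p)$. For every such $q$ there is the explicit solution
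\begin{equation}\label{eq:profile}
 \Phi(x)=K|x|^{-\alpha},\qquad \alpha=\frac{p}{q+1-p},\qquad
 K=\bigl[\alpha^{p-1}\bigl(n-p-(p-1)\alpha\bigr)\bigr]^{\frac1{q+1-p}}.
\end{equation}
Write $q_m=mp/(m-p)-1$ for the Sobolev exponent in dimension $m$, with $q_m=\infty$ if $m\le p$. Xu and Yang~\cite{XY} recently proved that for $q<q_n$ every nonremovable singularity is asymptotic to $\Phi$. We show that this statement is true precisely when
\begin{equation}\label{eq:range}
 \frac{n(p-1)}{n-p}<q<q_{n-1},\qquad q\ne q_n.
\end{equation}

When $p=2$, the singularities with $q\le(n+2)/(n-2)$ were classified by Lions~\cite{Lions}, Aviles~\cite{Aviles}, Gidas--Spruck~\cite{GS} and Caffarelli--Gidas--Spruck~\cite{CGS}. Above the Sobolev exponent, Bidaut-V\'eron--V\'eron~\cite{BVV} treated the solutions that are \emph{assumed} to satisfy
\begin{equation}\label{eq:upper}
 u(x)\le C_0|x|^{-\alpha}\qquad(0<|x|<1/2).
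\end{equation}
Such a solution is either regular or asymptotic to a homogeneous solution $|x|^{-\alpha}\omega(x/|x|)$, and $\omega$ is constant if $q<q_{n-1}$. Hypothesis \eqref{eq:upper} also appears in the recent supercritical theorem of~\cite{XYdrift} for an equation with drift. At $q=q_{n-1}$, the profile $\omega$ solves the Yamabe equation on $\Sph^{n-1}$ and need not be constant. Dancer--Guo--Wei~\cite{DGW} found nonconstant profiles for $q$ between $q_{n-1}$ and the Joseph--Lundgren exponent of dimension $n-1$.

For general $p$, after the work of Serrin~\cite{Serrin}, radial singularities were described by Guedda--V\'eron~\cite{GV}, and arbitrary singularities below the Serrin exponent by Bidaut-V\'eron~\cite{BV}. Homogeneous solutions were studied by Lin--Ma~\cite{LM}. Serrin--Zou~\cite[Theorem~IV(b)]{SZ} proved that \eqref{eq:upper} holds with $C_0=C_0(n,p,q)$ when $q<q_n$. The Serrin-critical case, the intermediate range and the case $q=q_n$ were settled in~\cite{XYSerrin}, \cite{XY} and~\cite{Yang}, respectively. We know of no earlier classification for $q>q_n$ without additional hypotheses on the solution, even for $p=2$.

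By a \emph{solution} of \eqref{eq:main} we mean a nonnegative function in $(W^{1,p}_{\loc}\cap L^\infty_{\loc})(B_1\setminus\{0\})$ that satisfies the equation in the sense of distributions in $B_1\setminus\{0\}$. For $q<q_n$ local boundedness is automatic, so this is the class used in~\cite{XY}. For $q>q_n$ it only expresses that the singularity is isolated, by excluding functions such as $\Phi(\cdot-x_0)$ with $0<|x_0|<1$. The origin is \emph{removable} if $u$ is the restriction of a locally bounded weak solution in $B_1$.

\begin{theorem}\label{thm:main}
Let $q$ satisfy \eqref{eq:range}, and let $u$ be a solution of \eqref{eq:main}. Then precisely one of the following occurs:
\begin{enumerate}
\item the origin is removable;
\item $r^\alpha u(r\,\cdot)\to\Phi$ in $C^1_{\loc}(\R^n\setminus\{0\})$ as $r\downarrow0$, and so $\lim_{x\to0}|x|^\alpha u(x)=K$.
\end{enumerate}
\end{theorem}

In particular, \eqref{eq:upper} holds throughout \eqref{eq:range}, with a constant depending on $u$. If $p\ge n-1$, as for the Laplacian in $\R^3$, there is no upper restriction on $q$.

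At $q=q_n$ the alternative fails because of the Fowler solutions; see~\cite{Yang}. It also fails for every remaining exponent.

\begin{theorem}\label{thm:sharp}
Let $1<p<n-1$ and $q\ge q_{n-1}$. There are infinitely many nonconstant positive functions $\omega\in C^\infty(\Sph^{n-1})$ such that $|x|^{-\alpha}\omega(x/|x|)$ solves $-\Delta_pu=u^q$ in $\R^n\setminus\{0\}$. If $q>q_{n-1}$, then $\max\omega$ can be taken arbitrarily large.
\end{theorem}

We do not decide whether \eqref{eq:upper} holds for $q\ge q_{n-1}$ with a constant depending on $u$.

The first obstacle to Theorem~\ref{thm:main} is that for $q>q_n$ there is no Liouville theorem, and blow-up limits come with no pointwise decay. The continuous Steiner symmetrization of Brock~\cite{Brock1,Brock2} was brought to this problem in~\cite{Yang,XY}, where it is applied to global solutions with two-sided power bounds. We use the deformation of~\cite{XY}, but apply it to $u$ \emph{before} blowing up, with a bounded velocity that changes on a very short interval. The error then comes only from a fixed region where $u$ is regular. As a result, the asymmetry of $u$ in any box of length $r$ is $O(r)$. The asymmetry scales like the energy, that is, like $r^{n-p(\alpha+1)}$, and $n-p(\alpha+1)<1$ exactly when $q<q_{n-1}$. In that case it disappears in the blow-up limits.

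The second obstacle is that bounded entire solutions exist, so finding one as a limit is no contradiction. We therefore estimate $\nabla u^{-1/\alpha}$, which is uniformly bounded over all radial limits, and we run the doubling argument of Pol\'a\v cik--Quittner--Souplet~\cite{PQS} only on the set where this gradient is too large. This yields compactness of the rescalings of $u^{-1/\alpha}$ without \eqref{eq:upper}.

Section~\ref{sec:prelim} contains basic estimates and the description of radial solutions. The Steiner estimate is proved in Section~\ref{sec:steiner}, and the symmetry of the limits in Section~\ref{sec:rigidity}. Theorems~\ref{thm:main} and~\ref{thm:sharp} are proved in Sections~\ref{sec:proof} and~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}
We always assume $q>n(p-1)/(n-p)$, and we put
\[
 \beta=n-p-(p-1)\alpha>0,\qquad \delta=p(\alpha+1)-n=\alpha-\beta.
\]
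Then $\alpha q=n-\beta$ and $K^{q+1-p}=\alpha^{p-1}\beta$. Since $q<q_m$ is equivalent to $p(\alpha+1)>m$, condition \eqref{eq:range} reads $\delta>-1$, $\delta\ne0$. The supercritical case is $\delta<0$.

By the interior $C^{1,\eta}$ estimates of~\cite{DiB,Tol}, solutions are $C^1$, and locally bounded families of solutions are precompact in $C^1_{\loc}$. By the strong maximum principle we may assume $u>0$. A positive solution is smooth wherever its gradient is nonzero.

\begin{lemma}\label{lem:basic}
Let $u>0$ be a solution of \eqref{eq:main}. Then:
\begin{enumerate}
\item $u\ge\min_{\partial B_r}u$ in $B_r\setminus\{0\}$ for $0<r<1$;
\item $\inf_{B_R(x)}u\le C(n,p,q)R^{-\alpha}$ whenever $B_R(x)\subset B_1\setminus\{0\}$;
\item $\nabla\min\{u,M\}\in L^p(B_{1/2})$ for every $M>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compare $u$ with the $p$-harmonic function $\min_{\partial B_r}u-\varepsilon|x|^{-(n-p)/(p-1)}$ and let $\varepsilon\downarrow0$. Next let $0\le\psi\in C_c^\infty(B_1\setminus\{0\})$. The test functions $\psi^pu^{1-p}$ and $\psi^p(M-u)_+$, with the inequalities of Young and H\"older, give
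\[
 \int u^{q+1-p}\psi^p\le\int|\nabla\psi|^p,\qquad
 \int_{\{u<M\}}|\nabla u|^p\psi^p\le(pM)^p\int|\nabla\psi|^p.
\]
The first inequality implies (ii). The second implies (iii), because cutting off $\psi$ in $B_\rho$ costs only $O(\rho^{n-p})$.
\end{proof}

The next lemma is a variant of~\cite[Lemma~3.1]{XY}, whose two-power barrier does not require $q<q_n$.

\begin{lemma}\label{lem:removable}
If $u>0$ is a solution of \eqref{eq:main} and $|x|^\alpha u(x)\to0$ as $x\to0$, then the origin is removable.
\end{lemma}

\begin{proof}
Fix $0<\gamma<\min\{\alpha,(n-p)/p,p/q\}$. Choose $R<1$ with $|x|^pu^{q+1-p}<\beta\gamma^{p-1}$ in $B_R\setminus\{0\}$, and $A$ with $u\le AR^{-\gamma}$ on $\partial B_R$. Let $h=Ar^{-\gamma}+\varepsilon r^{-\alpha}$, where $r=|x|$. The function $k=-rh'$ satisfies $k\ge\gamma h$ and $rk'\ge-\alpha k$, so
\[
 -\Delta_ph=r^{-p}k^{p-2}\bigl((n-p)k+(p-1)rk'\bigr)\ge\beta\gamma^{p-1}r^{-p}h^{p-1}.
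\]
If $\tau=\sup_{B_R\setminus\{0\}}u/h>1$, the supremum is attained at an interior point, since $u/h\to0$ at the origin. At that point $\nabla u=\tau\nabla h\ne0$ and $D^2u\le\tau D^2h$. Hence $u^q\ge-\Delta_p(\tau h)\ge\beta\gamma^{p-1}r^{-p}u^{p-1}$ there, contrary to the choice of $R$. Letting $\varepsilon\downarrow0$, we get $u\le A|x|^{-\gamma}$.

The gradient estimate for $r^\gamma u(r\,\cdot)$ now gives $|\nabla u|\le C|x|^{-\gamma-1}$. Thus $u\in W^{1,p}(B_R)$, and the equation holds across the origin, the error from a cutoff in $B_\rho$ being $O(\rho^{n-p-(p-1)\gamma})$. Since $u^q\in L^s(B_R)$ for some $s>n/p$, $u$ is locally bounded by~\cite[Theorem~1]{Serrin}.
\end{proof}

A \emph{radial profile} is a function $V>0$ on $(0,\infty)$ with $V'<0$ such that $V(|x|)$ solves the equation in $\R^n\setminus\{0\}$. Let $\Theta$ be the regular radial solution with $\Theta(0)=1$, that is,
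\begin{equation}\label{eq:Theta}
 \Theta(r)=1-\int_0^r\Bigl(\rho^{1-n}\int_0^\rho\tau^{n-1}\Theta(\tau)^q\dd\tau\Bigr)^{1/(p-1)}\dd\rho.
\end{equation}
It exists and is unique near $0$ by the contraction principle, and it continues uniquely while it is positive. The following facts are classical, cf.~\cite{GV,BV}. We derive them from the energy used in~\cite[Section~5]{XY}.

\begin{lemma}\label{lem:radial}
\begin{enumerate}
\item If $\delta>0$, every radial profile $V\ne\Phi$ satisfies $r^\alpha V\to K$ as $r\to0$ and $r^\alpha V\to0$ as $r\to\infty$.
\item If $\delta<0$, then $\Theta$ is a radial profile and $(r^\alpha\Theta,-r^{\alpha+1}\Theta')\to(K,\alpha K)$ as $r\to\infty$. Every radial profile $V\ne\Phi$ equals $\lambda^\alpha\Theta(\lambda\,\cdot)$ for some $\lambda>0$. Consequently there is $L_0=L_0(n,p,q)$ such that
\begin{equation}\label{eq:L0}
 |(V^{-1/\alpha})'|\le L_0\quad\text{for every radial profile }V.
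\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
With $t=\log r$, $v=r^\alpha V$ and $\zeta=-r^{\alpha+1}V'$, the equation becomes
\begin{equation}\label{eq:system}
 v_t=\alpha v-\zeta,\qquad(\zeta^{p-1})_t+\beta\zeta^{p-1}=v^q.
\end{equation}
The flux $r^{n-1}|V'|^{p-1}$ has derivative $r^{n-1}V^q$. It is therefore increasing and at least $r^nV^q/n$, and $V(r)\ge\int_r^\infty|V'|\ge\frac{p-1}{n-p}r|V'(r)|$. Hence $v^q/n\le\zeta^{p-1}\le Cv^{p-1}$, so the orbit is bounded. The energy
\[
 \mathcal E=\frac{p-1}p\zeta^p-\alpha v\zeta^{p-1}+\frac{v^{q+1}}{q+1}+\frac{\delta\alpha^{p-1}}pv^p
\]
satisfies $\mathcal E_t=\delta\bigl(\zeta^{p-1}-(\alpha v)^{p-1}\bigr)(\zeta-\alpha v)$. As $t\to\pm\infty$, translates of the orbit subconverge to orbits of constant energy. On these $\zeta=\alpha v$, so they are equilibria. Thus at each end the orbit tends either to $(0,0)$, where $\mathcal E=0$, or to $(K,\alpha K)$, where $\mathcal E=(\frac1{q+1}-\frac1p)K^{q+1}<0$. If the two limits agree, then $\mathcal E$ is constant and $V=\Phi$. Otherwise the sign of $\delta$ fixes their order. This proves (i).

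If $\delta<0$ and $V\ne\Phi$, then $r^\alpha V\to0$ as $r\to0$. By Lemma~\ref{lem:removable} and uniqueness, $V$ is a rescaling of $\Theta$. Along $\Theta$ itself, $\mathcal E$ starts from $0$, becomes negative and is nonincreasing. At a zero of $\Theta$ we would have $\mathcal E\ge0$, so $\Theta$ is a radial profile. Finally, $(\Theta^{-1/\alpha})'$ is continuous on $[0,\infty)$ and tends to $K^{-1/\alpha}=(\Phi^{-1/\alpha})'$ at infinity. Its supremum is invariant under rescaling, which gives \eqref{eq:L0}.
\end{proof}

\section{A quantitative Steiner estimate}\label{sec:steiner}
In this section we bound the asymmetry of a solution at all scales. Fix $e\in\Sph^{n-1}$ and identify $x=y+ze$ with $(y,z)\in e^\perp\times\R$. Let $v$ be a continuous function with values in $[0,\infty]$. An \emph{arch} of $v$ in the direction $e$ consists of a closed ball $Q\subset e^\perp$ and real numbers $z_1<z_2<z_3<z_4$ and $0<s_1<s_2$ such that:
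\begin{itemize}
\item $v$ is finite and $C^1$ near $Q\times[z_1,z_2]$ and $Q\times[z_3,z_4]$, with $v_z>0$ on the first set and $v_z<0$ on the second;
\item $v<s_1$ on $Q\times\{z_1,z_4\}$, and $v>s_2$ on $Q\times[z_2,z_3]$.
\end{itemize}
We call $Q\times[z_1,z_4]$ the \emph{box} of the arch. For $(y,s)\in P:=Q\times[s_1,s_2]$, the set $\{z\in[z_1,z_4]:v(y,z)>s\}$ is an interval $(a(y,s),b(y,s))$, with midpoint $c=(a+b)/2$. The functions $a,b$ are $C^1$. With $D=D_{y,s}$, their gradients $Da$ and $Db$ are the values of $(-\nabla_yv,1)/v_z$ at the two endpoints. Hence
\begin{equation}\label{eq:reflection}
 Da=-Db\iff\nabla v(y,b)=R_e\nabla v(y,a),\qquad R_e\xi:=\xi-2(\xi\cdot e)e.
\end{equation}

For $\xi\in e^\perp$ and $\tau>0$ let $g(\xi,\tau)=\frac1p(1+|\xi|^2)^{p/2}\tau^{1-p}$. Changing variables from $z$ to $s$, we see that the integral of $|\nabla v|^p/p$ over the part of the box where $s_1<v<s_2$ equals
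\begin{equation}\label{eq:graph}
 \int_P\bigl[g(Da)+g(-Db)\bigr]\dd y\dd s.
\end{equation}
The function $g=\frac\tau p|(1,\xi)/\tau|^p$ is strictly convex, because $|\cdot|^p$ is strictly convex and $(1,\xi)/\tau$ determines $(\xi,\tau)$. Therefore the \emph{asymmetry density}
\[
 \A_v=\tfrac12\bigl(\nabla g(Da)-\nabla g(-Db)\bigr)\cdot(Da+Db)
\]
is continuous and nonnegative on $P$, and it vanishes exactly where $Da=-Db$.

\begin{proposition}\label{prop:key}
Let $u>0$ be a solution of \eqref{eq:main}. There is a constant $C_*$, depending on $u$, such that
\begin{equation}\label{eq:key}
 \int_P\A_u\dd y\dd s\le C_*(z_4-z_1)
\end{equation}
for every arch of $u$, in any direction, whose box lies in $B_{1/2}\setminus\{0\}$.
\end{proposition}

We use Brock's construction~\cite{Brock1,Brock2} in the form given in~\cite[Section~4]{XY}. Our velocity is not odd, and we need the size of the energy loss, so we include the proofs of the next two lemmas. They follow those of~\cite{XY}.

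Let $\varphi\in C^\infty(\R)$ be nondecreasing with $|\varphi|\le1$, and let $F_t$ be the flow of $\dot c=-\varphi(c)$. For $t\ge0$,
\begin{equation}\label{eq:flow}
 F_t'(c)=\exp\Bigl(-\int_0^t\varphi'(F_\tau(c))\dd\tau\Bigr)\in(0,1].
\end{equation}
Given a finite union $A$ of compact intervals, translate each component so that its midpoint follows the flow. When components touch, treat their union as one component and continue. Call the set obtained at time $t$ by this rule $T_tA$. Then, for $h\ge0$,
\begin{equation}\label{eq:sets}
\begin{gathered}
 |T_tA|=|A|,\qquad T_tA\subset A+[-t,t],\\
 A+[-h,h]\subset B\ \Longrightarrow\ T_tA+[-h,h]\subset T_tB.
\end{gathered}
\end{equation}
The first two properties are clear. For intervals with midpoints $c_A,c_B$ and half-lengths $\ell_A,\ell_B$, the inclusion in the third means $|c_A-c_B|\le\ell_B-\ell_A-h$, and this is preserved by \eqref{eq:flow}. For finite unions, apply this to the components up to the first collision in either set, and start again. There are only finitely many collisions.

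For a bounded open set $A\subset\R$, let $S_tA$ be the union of the sets $T_tA'$ over all finite unions $A'\subset A$ of compact intervals. By exhaustion, \eqref{eq:sets} holds for $S_t$. By compactness, $S_t$ commutes with bounded increasing unions of open sets. Hence, for a compactly supported Lipschitz function $v\ge0$, there is a unique function $S_tv\ge0$ with
\[
 \{z:S_tv(y,z)>s\}=S_t\{z:v(y,z)>s\}\qquad(y\in e^\perp,\ s>0).
\]
It is equimeasurable with $v$ on every line parallel to $e$.

\begin{lemma}\label{lem:flow}
Let $v\ge0$ be Lipschitz with compact support. Then so is $S_tv$, and:
\begin{enumerate}
\item $\min_{|\tau|\le t}v(x+\tau e)\le S_tv(x)\le\max_{|\tau|\le t}v(x+\tau e)$;
\item if $\varphi=0$ on $[-\varepsilon,\varepsilon]$, $T>0$ and $\{v>T\}\subset B_\varepsilon$, then $S_tv=v$ on $\{v>T\}$;
\item $\int_{Y\times\R}|\nabla S_tv|^p\le\int_{Y\times\R}|\nabla v|^p$ for every Borel set $Y\subset e^\perp$.
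\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound in (i) follows from \eqref{eq:sets}, and the lower bound from $z\in T_t[z-t,z+t]$. In (ii), the sections of $\{v>s\}$ with $s\ge T$ do not move.

Let $v_1,v_2$ be functions as in the lemma, and let $\kappa\ge0$ be nondecreasing. We claim that if
\begin{equation}\label{eq:modulus}
 v_1(x')\le v_2(x)+\kappa(|x-x'|)\quad\text{for all }x,x',
\end{equation}
then the same holds for $S_tv_1,S_tv_2$. Fix $x=(y,z)$ and $x'=(y',z')$, and put $h=|z-z'|$, $k=\kappa(|x-x'|)$. For $s>0$, \eqref{eq:modulus} gives $\{v_1(y',\cdot)>s+k\}+[-h,h]\subset\{v_2(y,\cdot)>s\}$. By \eqref{eq:sets}, $S_tv_1(x')>s+k$ then implies $S_tv_2(x)>s$. This proves the claim. Taking $v_1=v_2=v$ and $\kappa$ linear shows that $S_tv$ is Lipschitz.

For (iii), let $p'=p/(p-1)$, $0<d\le1$, and
\[
 H_dv(x)=\sup_{\xi\in\R^n}\bigl\{v(x+d\xi)-d|\xi|^{p'}/p'\bigr\}.
\]
The supremum may be restricted to $|\xi|\le(p'\operatorname{Lip}v)^{p-1}$. So $H_dv$ is Lipschitz, and the quotients $(H_dv-v)/d$ are nonnegative, uniformly bounded and supported in a fixed ball. At each point where $v$ is differentiable, they converge as $d\downarrow0$ to $\sup_\xi\{\nabla v\cdot\xi-|\xi|^{p'}/p'\}=|\nabla v|^p/p$. The same is true with $S_tv$ in place of $v$. The claim, with $v_1=v$, $v_2=H_dv$ and $\kappa(r)=d(r/d)^{p'}/p'$, gives $H_dS_tv\le S_tH_dv$. By equimeasurability on lines,
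\[
 \int_{Y\times\R}(H_dS_tv-S_tv)\le\int_{Y\times\R}(H_dv-v).
\]
Divide by $d$ and let $d\downarrow0$.
\end{proof}

Write $E(v)=\frac1p\int_{\R^n}|\nabla v|^p$.

\begin{lemma}\label{lem:loss}
Let $v$ be as in Lemma~\ref{lem:flow}, and fix an arch of $v$. Then
\[
 E(S_tv)\le E(v)-t\int_P\varphi'(c)\A_v\dd y\dd s+Ct^2\qquad(0<t<t_0),
\]
where $C$ and $t_0$ depend only on $\varphi$, the arch, and the values of $v$ near the box.
\end{lemma}

\begin{proof}
Split $v=\min\{v,s_1\}+\bar v+(v-s_2)_+$. The map $S_t$ commutes with these three truncations, and their energies add up. By Lemma~\ref{lem:flow}(iii), it suffices to find the stated loss for $\bar v$ on $Q\times\R$.

Choose $\sigma>0$ so that $\bar v=0$ on $Q\times([z_1-\sigma,z_1]\cup[z_4,z_4+\sigma])$. Let $\psi(z)$ be a Lipschitz cutoff equal to $1$ on $[z_1,z_4]$ and to $0$ outside $[z_1-\sigma,z_4+\sigma]$. Put $v_1=\psi\bar v$ and $v_2=\bar v-v_1$. For $y\in Q$ and $t<\sigma/2$, the moving intervals of $v_1$ and $v_2$ do not meet. Thus $S_t\bar v=S_tv_1+S_tv_2$ on $Q\times\R$, with disjoint supports, and the energy of $v_2$ there does not increase.

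For $y\in Q$ and $s_1<s<s_2$, the section of $\{S_tv_1>s-s_1\}$ is $(a^t,b^t)$, where $a^t=a+F_t(c)-c$ and $b^t=b+F_t(c)-c$. With $\vartheta=(1-F_t'(c))/2\in[0,1/2)$ we have
\[
 Da^t=Da-\vartheta(Da+Db),\qquad -Db^t=-Db+\vartheta(Da+Db).
\]
These are convex combinations of $Da$ and $-Db$, so their last components are positive and \eqref{eq:graph} applies to $a^t,b^t$. By \eqref{eq:flow}, $\vartheta=\frac t2\varphi'(c)+O(t^2)$. Hence, uniformly on $P$,
\[
 g(Da^t)+g(-Db^t)=g(Da)+g(-Db)-t\varphi'(c)\A_v+O(t^2).
\]
Integrating over $P$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\textit{Step 1. A fixed extension.}
Let $\tilde u=u$ in $B_{1/2}\setminus\{0\}$ and $\tilde u=0$ outside $B_1$. In the remaining annulus, let $\tilde u$ be the $p$-harmonic function with these boundary values. The data are $C^{1,\eta}$, so this function is $C^1$ up to the boundary by Lieberman's theorem~\cite{Lieberman}. In particular, $\Lambda:=\|\nabla\tilde u\|_{L^\infty(\R^n\setminus B_{1/4})}<\infty$. Integrating by parts in the ball and in the annulus, we find $C_1=C_1(u)$ such that
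\begin{equation}\label{eq:almost}
 \Bigl|\int_{\R^n}|\nabla\tilde u|^{p-2}\nabla\tilde u\cdot\nabla\phi-\int_{\R^n}\tilde u^q\phi\Bigr|
 \le C_1\sup_{|x|\ge1/2}|\phi|
\end{equation}
for every compactly supported Lipschitz function $\phi$ vanishing near the origin. We set $C_*=C_1\Lambda$.

\smallskip\noindent
\textit{Step 2. The energy comparison.}
Fix the arch, and let $\varphi$ be as above, with $\varphi=0$ on some interval $[-\varepsilon,\varepsilon]$. We claim that
\begin{equation}\label{eq:weighted}
 \int_P\varphi'(c)\A_u\dd y\dd s\le C_*.
\end{equation}
Choose $M$ so that $\tilde u<M-1$ outside $B_\varepsilon$ and on the box. Put $v=\min\{\tilde u,M\}$. We do not know that $u$ tends to infinity at the origin, so we approximate $v$ by the Lipschitz functions
\[
 v_k=\max\bigl\{v,\ M\min\{1,(2-k|x|)_+\}\bigr\}.
\]
They equal $M$ in $B_{1/k}$ and $v$ outside $B_{2/k}$. By Lemma~\ref{lem:basic}(iii) and $p<n$, $\nabla v_k\to\nabla v$ in $L^p$. For large $k$, $v_k=u$ in a fixed neighborhood of the box, and $\{v_k>M-1\}\subset B_\varepsilon$.

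Fix $0<t<1/4$ and let $\phi_k=S_tv_k-v_k$. By Lemma~\ref{lem:flow}(ii), $\phi_k$ vanishes in $B_{1/k}$ and on $\{\tilde u>M-1\}$. So \eqref{eq:almost} holds for $\phi_k$ with $v$ in place of $\tilde u$. Lemma~\ref{lem:flow}(i) gives $|\phi_k(x)|\le\int_{-t}^t|\partial_ev_k(x+\tau e)|\dd\tau$. Together with Lemma~\ref{lem:flow}(iii), this yields
\[
 \sup_{|x|\ge1/2}|\phi_k|\le\Lambda t,\qquad\|\phi_k\|_{L^p}\le Ct,\qquad\|\nabla\phi_k\|_{L^p}\le C.
\]
Here and below, $C$ may depend on $M$, but not on $k$ or $t$. Let $\eta=\min\{1,p-1\}$. Since $q>p-1$, the function $s^q$ is $\eta$-H\"older on $[0,M]$. Since $1+\eta\le p$ and $\phi_k$ is supported in $B_2$, equimeasurability gives
\[
 0=\int\frac{(v_k+\phi_k)^{q+1}-v_k^{q+1}}{q+1}
 \le\int v_k^q\phi_k+C\int|\phi_k|^{1+\eta}
 \le\int v_k^q\phi_k+Ct^{1+\eta}.
\]
By convexity and \eqref{eq:almost}, as $k\to\infty$ with $t$ fixed,
\begin{align*}
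 E(S_tv_k)-E(v_k)&\ge\int|\nabla v_k|^{p-2}\nabla v_k\cdot\nabla\phi_k
 =\int|\nabla v|^{p-2}\nabla v\cdot\nabla\phi_k+o(1)\\
 &\ge\int v^q\phi_k-C_*t+o(1)\ \ge\ -Ct^{1+\eta}-C_*t+o(1).
\end{align*}
Lemma~\ref{lem:loss} applies to $v_k$ with constants independent of $k$. Letting $k\to\infty$, dividing by $t$ and letting $t\downarrow0$, we obtain \eqref{eq:weighted}.

\smallskip\noindent
\textit{Step 3. The choice of the velocity.}
Take $\varphi(z)=(z_4-z_1)^{-1}\int_0^z\chi$, where $\chi\in C_c^\infty((z_1,z_4)\setminus\{0\})$ and $0\le\chi\le1$. Let $\chi$ increase to $1$ on $(z_1,z_4)\setminus\{0\}$. Then \eqref{eq:weighted} gives \eqref{eq:key} with $P$ replaced by $P\cap\{c\ne0\}$. Almost everywhere on $\{c=0\}$ we have $Dc=0$, and hence $\A_u=0$.
\end{proof}

\section{Radial symmetry of the limiting solutions}\label{sec:rigidity}
Let $u>0$ be a solution of \eqref{eq:main}, and put $w=u^{-1/\alpha}$. Given $x_j\to0$ and $r_j\to0$, consider
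\begin{equation}\label{eq:blowup}
 u_j(x)=r_j^\alpha u(x_j+r_jx),\qquad w_j(x)=u_j(x)^{-1/\alpha}=\frac{w(x_j+r_jx)}{r_j}.
\end{equation}
We need two cases: $|x_j|/r_j\to\infty$, where we set $\Omega=\R^n$, and $x_j=0$, where we set $\Omega=\R^n\setminus\{0\}$. We take limits of $w_j$, so the limit of $u_j$ may be infinite on a closed set about which nothing is known in advance.

\begin{lemma}\label{lem:limit}
Assume that $\delta>-1$ and that $w_j\to W$ locally uniformly in $\Omega$. Then $U=W^{-\alpha}:\Omega\to(0,\infty]$ is continuous, $u_j\to U$ in $C^1_{\loc}(\{U<\infty\})$, and:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $U$ is a $C^1$ weak solution of $-\Delta_pU=U^q$ in $\{U<\infty\}$;
\item the infimum of $U$ over every open half-space is zero;
\item $\A_U\equiv0$ for every arch of $U$ whose box does not contain the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
The convergence and (a) follow from the interior estimates. By Lemma~\ref{lem:basic}(ii), $\max W\ge R/C$ on each closed ball of radius $R$ in $\Omega$. This gives (b).

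An arch as in (c) is also an arch of $u_j$ for large $j$, and $\A_{u_j}\to\A_U$ uniformly on $P$. It corresponds to an arch of $u$, with parameter set $P_j$, whose box has length $r_j(z_4-z_1)$ and lies in $B_{1/2}\setminus\{0\}$. In passing from $u$ to $u_j$, the $y$-derivatives of $a,b$ are unchanged and their $s$-derivatives are multiplied by $r_j^{-\alpha-1}$. So the density $\A$ is multiplied by $r_j^{(\alpha+1)(p-1)}$, while $\dd y\dd s$ is multiplied by $r_j^{\alpha+1-n}$. Proposition~\ref{prop:key} therefore gives
\[
 \int_P\A_{u_j}=r_j^{\delta}\int_{P_j}\A_u\le C_*(z_4-z_1)\,r_j^{1+\delta}\longrightarrow0.\qedhere
\]
\end{proof}

The next result is a version of Brock's local symmetry theorem~\cite[Theorem~6.1]{Brock2}. We give a direct proof, since $U$ may take the value $\infty$ and is not known to decay.

\begin{proposition}\label{prop:rigidity}
Let $U:\R^n\to(0,\infty]$ be continuous and satisfy \textup{(a)--(c)}. Then $U(x)=V(|x-x_*|)$ for some $x_*\in\R^n$ and some radial profile $V$.
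\end{proposition}

\begin{proof}
Call $x$ \emph{regular} if $U(x)<\infty$ and $\nabla U(x)\ne0$. The open set $\{U<\infty\}$ is nonempty by (b), and the regular points are dense in it by (a). For a regular point $x_0$, put $s=U(x_0)$ and $\nu=\nabla U(x_0)/|\nabla U(x_0)|$. For $e$ in the hemisphere $H=\{e\in\Sph^{n-1}:e\cdot\nu>0\}$, let
\[
 \ell(e)=\inf\{\tau>0:U(x_0+\tau e)\le s\}\in(0,\infty].
\]

\smallskip\noindent
\textit{Step 1. If $\ell=\ell(e)<\infty$, then}
\begin{equation}\label{eq:chord}
 \nabla U(x_0+\ell e)=R_e\nabla U(x_0).
\end{equation}
Suppose first that $\partial_eU(x_0+\ell e)<0$. By continuity, $x_0$ and $x_0+\ell e$ are then the endpoints $(y,a)$ and $(y,b)$ of a chord of an arch. Replacing $Q$ by small balls in $Q\setminus\{0\}$ and using (c), we get $\A_U=0$ on a dense subset of $P$, hence on $P$. Now \eqref{eq:reflection} gives \eqref{eq:chord}.

In general, let $\psi(\tau)=U(x_0+\tau e)$. By Sard's theorem in one variable, there are regular values $s_j\downarrow s$ of $\psi$ on $\{\psi<\infty\}$. The first case applies to the component of $\{\psi>s_j\}$ containing $\ell/2$. Its endpoints tend to $0$ and $\ell$, so \eqref{eq:chord} follows in the limit.

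\smallskip\noindent
\textit{Step 2. Every regular point lies on a good sphere.}
We call a sphere \emph{good} if, on it, $U$ is a finite constant and $\nabla U$ is a constant positive multiple of the inner unit normal.

The set $H_0=\{e\in H:\ell(e)<\infty\}$ is nonempty by (b). By \eqref{eq:chord}, each chord with $e\in H_0$ is transversal to $\{U=s\}$ at both ends. The implicit function theorem shows that $H_0$ is open and $\ell\in C^1(H_0)$. Differentiate $U(x_0+\ell(e)e)=s$ in a direction $\xi\perp e$. By \eqref{eq:chord},
\[
 -(e\cdot\nu)\,\partial_\xi\ell+\ell\,(\xi\cdot\nu)=0.
\]
So on a component $H_1$ of $H_0$ we have $\ell(e)=2\rho\,e\cdot\nu$ with a constant $\rho>0$. If $e\in H\cap\overline{H_1}$, then $U(x_0+2\rho(e\cdot\nu)e)=s$ by continuity, so $e\in H_0$ and hence $e\in H_1$. As $H$ is connected, $H_1=H$. The points $x_0+2\rho(e\cdot\nu)e$, together with $x_0$, fill the sphere $\partial B_\rho(x_0+\rho\nu)$, and the inner normal at such a point is $R_e\nu$. By \eqref{eq:chord}, this sphere is good.

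\smallskip\noindent
\textit{Step 3. If $\partial B_\rho(x_*)$ is good, then so is $\partial B_r(x_*)$ for $r$ near $\rho$.}
Let $s$ be the value of $U$ on the sphere. In a thin annulus about it, the level set $\{U=\sigma\}$ is, for $\sigma$ near $s$, a radial graph $\Gamma_\sigma$ that is $C^1$ jointly in the angle and in $\sigma$. The good sphere through a point of $\Gamma_\sigma$ is connected and cannot meet the boundary of the annulus. It therefore lies in $\Gamma_\sigma$ and, being a compact hypersurface, equals $\Gamma_\sigma$. Its center $X(\sigma)$ and radius $r(\sigma)$ are $C^1$, since they are determined by $n+1$ affinely independent points of the graph. Differentiating $U(X(\sigma)+r(\sigma)\theta)=\sigma$ gives
\[
 -|\nabla U|\,\bigl(X'(\sigma)\cdot\theta+r'(\sigma)\bigr)=1\qquad(\theta\in\Sph^{n-1}).
\]
Since $|\nabla U|$ does not depend on $\theta$, we get $X'=0$ and $r'<0$.

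\smallskip\noindent
\textit{Step 4. Conclusion.}
Take a good sphere $\partial B_\rho(x_*)$. Let $(r_1,r_2)\ni\rho$ be the maximal interval of radii of good spheres about $x_*$; it is open by Step~3. On the corresponding annulus $U=V(|x-x_*|)$ with $V'<0$, and by (a) the flux $r^{n-1}|V'|^{p-1}$ is increasing. If $r_2<\infty$, then $U$ is finite on $\partial B_{r_2}(x_*)$ and the flux is positive there. This sphere would be good, a contradiction. Hence $r_2=\infty$.

Suppose that $r_1>0$. The flux is bounded near $r_1$, so $U$ is finite on $\partial B_{r_1}(x_*)$, and hence near it. Thus $B_{r_1}(x_*)$ contains a regular point. By what we have just proved, the good sphere through this point and all larger concentric spheres are good. Comparing the directions of $\nabla U$ at distant points shows that their center is $x_*$. This contradicts the definition of $r_1$. So $r_1=0$.
\end{proof}

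\section{Asymptotic behavior at the singularity}\label{sec:proof}
In this section \eqref{eq:range} holds, $u>0$ is a solution of \eqref{eq:main}, and $w=u^{-1/\alpha}$. The following estimate takes the place of \eqref{eq:upper}.

\begin{proposition}\label{prop:gradient}
There is a constant $C$, depending on $u$, such that
\begin{equation}\label{eq:gradient}
 |\nabla w(x)|\le C\Bigl(1+\frac{w(x)}{|x|}\Bigr)\qquad(0<|x|\le1/4).
\end{equation}
\end{proposition}

\begin{proof}
If $\delta>0$, then \eqref{eq:upper} holds by~\cite{SZ}, so $u^{q+1-p}\le C|x|^{-p}$. Harnack's inequality~\cite{Serrin} and the interior gradient estimate give $|\nabla u|\le Cu/|x|$, which implies \eqref{eq:gradient}.

Let $-1<\delta<0$. With $L_0$ from \eqref{eq:L0}, put
\[
 L=L_0+1,\qquad \mathcal B=\{|\nabla w|\ge L\},\qquad \mu=|\nabla w|/w.
\]
It suffices to bound $|x|\mu(x)$ on $\mathcal B\cap\overline B_{1/4}$. If this fails, there are $y_j\in\mathcal B$ with $y_j\to0$ and $|y_j|\mu(y_j)\to\infty$. Let $x_j$ maximize $\mu(x)\bigl(\frac12|y_j|-|x-y_j|\bigr)$ over the compact set $\mathcal B\cap\overline B_{|y_j|/2}(y_j)$. Put $d_j=\frac12|y_j|-|x_j-y_j|$ and $r_j=1/\mu(x_j)$. Then
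\[
 x_j\to0,\qquad \frac{|x_j|}{r_j}\ge\frac{d_j}{r_j}\ge\frac{|y_j|\mu(y_j)}2\to\infty,
 \qquad \mu\le\frac2{r_j}\ \text{ on }\mathcal B\cap B_{d_j/2}(x_j).
\]
The functions \eqref{eq:blowup} therefore satisfy
\[
 w_j(0)=|\nabla w_j(0)|\ge L,\qquad|\nabla w_j|\le\max\{L,2w_j\}\quad\text{in }B_{d_j/(2r_j)}.
\]
In particular, $|\nabla\log(w_j+L)|\le2$ on balls that exhaust $\R^n$.

Suppose that $w_j(0)\to\infty$ along a subsequence. Then, on each compact set and for large $j$, $\hat u_j=u_j/u_j(0)$ lies between two positive constants. Moreover, $-\Delta_p\hat u_j=w_j(0)^{-p}\hat u_j^q$ and $|\nabla\hat u_j(0)|=\alpha$. A subsequence converges in $C^1_{\loc}$ to a nonconstant positive $p$-harmonic function on $\R^n$. This is impossible by Harnack's inequality.

So $w_j(0)$ is bounded, and a subsequence of $w_j$ converges locally uniformly in $\R^n$ to some $W$ with $W(0)\ge L>0$. The convergence is $C^1$ near the origin, so $|\nabla W(0)|\ge L$. But by Lemma~\ref{lem:limit} and Proposition~\ref{prop:rigidity}, $W=V(|x-x_*|)^{-1/\alpha}$ for a radial profile $V$. By \eqref{eq:L0}, $W$ is $L_0$-Lipschitz, a contradiction.
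\end{proof}

We measure the distance from $\Phi$ by
\[
 M_w(r)=\max_{|x|=r}\Bigl|\frac{w(x)}r-K^{-1/\alpha}\Bigr|,
\]
and we define $M_W$ in the same way for a limit $W$.

\begin{lemma}\label{lem:tangent}
Let $r_j\to0$ and $M_w(r_j)\to M_0\in(0,\infty)$. A subsequence of $w(r_j\,\cdot)/r_j$ converges locally uniformly in $\R^n\setminus\{0\}$ to a function $W$ such that
\begin{equation}\label{eq:ends}
 \Bigl(\lim_{\rho\to0}M_W(\rho),\ \lim_{\rho\to\infty}M_W(\rho)\Bigr)=
 \begin{cases}(\infty,0)&\text{if }\delta<0,\\ (0,\infty)&\text{if }\delta>0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:gradient} gives the scale-invariant bound $|\nabla\log(w+|x|)|\le C/|x|$. This yields the convergence, and also
\begin{equation}\label{eq:harnack}
 \max_{\partial B_r}w\le C\Bigl(r+\min_{\partial B_r}w\Bigr)\qquad(0<r\le1/4).
\end{equation}
The same inequality holds for $W$ and all $r>0$.

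We extend $U=W^{-\alpha}$ to the origin. By Lemma~\ref{lem:basic}(i), $\max_{\partial B_\rho}W$ is nondecreasing in $\rho$. Let $W_0$ be its limit as $\rho\downarrow0$. If $W_0=0$, set $U(0)=\infty$. If $W_0>0$, then \eqref{eq:harnack} shows that $U$ is bounded near the origin, and by Lemma~\ref{lem:removable} it extends as a $C^1$ solution with $U(0)=W_0^{-\alpha}$. In both cases $U:\R^n\to(0,\infty]$ is continuous and satisfies (a)--(c) of Lemma~\ref{lem:limit}. By Proposition~\ref{prop:rigidity}, $U=V(|x-x_*|)$. Since $M_W(1)=M_0>0$, we have $U\ne\Phi$.

If $\delta<0$, then either $x_*\ne0$ or $V$ is a rescaling of $\Theta$. In both cases $W(0)>0$, and $|x|^\alpha U\to K$ at infinity by Lemma~\ref{lem:radial}(ii). This is \eqref{eq:ends}. If $\delta>0$, then $V$ is unbounded, so \eqref{eq:upper} forces $x_*=0$. Now \eqref{eq:ends} follows from Lemma~\ref{lem:radial}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
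We claim that $M_w(r)$ tends either to $0$ or to $\infty$ as $r\downarrow0$. If not, by continuity there is a sequence as in Lemma~\ref{lem:tangent}, and $M_w(r_j\rho)\to M_W(\rho)$ locally uniformly in $\rho>0$. By \eqref{eq:ends}, $\limsup_{r\downarrow0}M_w(r)=\infty$, and $M_w<1$ on intervals that are arbitrarily close to $0$ and have arbitrarily large ratio of endpoints. Consequently the set $\{M_w<1\}$ has components $(r_j^-,r_j^+)$ with
\[
 0<r_j^-<r_j^+\to0,\qquad r_j^+/r_j^-\to\infty,\qquad M_w(r_j^\pm)=1.
\]
If $\delta<0$, apply Lemma~\ref{lem:tangent} to $r_j^+$; the limit satisfies $M_W\le1$ on $(0,1]$. If $\delta>0$, apply it to $r_j^-$; the limit satisfies $M_W\le1$ on $[1,\infty)$. Either conclusion contradicts \eqref{eq:ends}, and the claim follows.

If $M_w(r)\to\infty$, then $w(x)/|x|\to\infty$ by \eqref{eq:harnack}. This means that $|x|^\alpha u(x)\to0$, and the origin is removable by Lemma~\ref{lem:removable}. If $M_w(r)\to0$, then $|x|^\alpha u(x)\to K$, and the interior estimates upgrade this to the convergence in (ii). In that case $u$ is unbounded, so the two alternatives exclude each other.
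\end{proof}

\section{Sharpness of the range}\label{sec:sharp}
For a positive function $\omega$ on $\Sph^{n-1}$, put $U=|x|^{-\alpha}\omega(x/|x|)$ and $G=(\alpha^2\omega^2+|\nabla\omega|^2)^{1/2}$. Then $-\Delta_pU-U^q=|x|^{-\alpha q}\mathcal N(\omega)$, where
\[
 \mathcal N(\omega)=-\diver_{\Sph^{n-1}}(G^{p-2}\nabla\omega)+\alpha\beta G^{p-2}\omega-\omega^q.
\]
Since $\nabla U\ne0$, positive $C^1$ weak solutions of $\mathcal N(\omega)=0$ are smooth. The only positive constant solution is $K$.

At the endpoint, an identity of Kazdan--Warner type~\cite{KW} replaces the conformal invariance available for $p=2$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $q=q_{n-1}$]
Here $\delta=-1$, so $p\beta=p(\alpha+1)=n-1$. The map $\mathcal N:C^{2,1/2}(\Sph^{n-1})\to C^{0,1/2}(\Sph^{n-1})$ is smooth near $K$, and
\[
 \mathcal N'(K)=(\alpha K)^{p-2}(-\Delta_{\Sph^{n-1}}-p\beta).
\]
Its kernel consists of the linear functions, and its range is their $L^2$-orthogonal complement. By the implicit function theorem, for small $a\in\R^n$ there are $b\in\R^n$ and a function $\xi$ orthogonal to the linear functions, with $\|\xi\|_{C^{2,1/2}}=O(|a|)$, such that
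\[
 \omega_a=K+a\cdot\theta+\xi\quad\text{satisfies}\quad\mathcal N(\omega_a)=b\cdot\theta.
\]
We show that $b=0$. For the corresponding $U$, the vector field
\[
 X=(b\cdot\nabla U)|\nabla U|^{p-2}\nabla U-\Bigl(\frac{|\nabla U|^p}p-\frac{U^{q+1}}{q+1}\Bigr)b
\]
has divergence $(b\cdot\nabla U)(\Delta_pU+U^q)$. It is homogeneous of degree $-p(\alpha+1)=1-n$, so its fluxes through $\partial B_1$ and $\partial B_2$ are equal. Since $\nabla U=-\alpha K\theta+O(|a|)$ on $\Sph^{n-1}$, this gives
\[
 0=\int_{\Sph^{n-1}}(b\cdot\theta)(b\cdot\nabla U)\dd\theta
 =\Bigl(-\frac{\alpha K|\Sph^{n-1}|}n+O(|a|)\Bigr)|b|^2.
\]
Thus $b=0$ for small $a$. The functions $\omega_a$ with $a\ne0$ are distinct nonconstant positive solutions.
\end{proof}

Beyond the endpoint we match solutions that oscillate about a cylindrical singular solution. For $p=2$ and a singular line, this idea is due to Dancer--Guo--Wei~\cite{DGW}. To reach every $q$, we let the dimension of the singular subspace depend on $q$.

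\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $q>q_{n-1}$]
Now $p(\alpha+1)<n-1$. Let $m$ be the least integer greater than $p(\alpha+1)$. Then $p<m\le n-1$ and $k:=n-m\ge1$. The parameters of dimension $m$ are
\[
 \delta_m=p(\alpha+1)-m\in[-1,0),\qquad\beta_m=\alpha-\delta_m=\beta-k>0,\qquad K_m^{q+1-p}=\alpha^{p-1}\beta_m.
\]
In this proof $\Theta$ denotes the solution of \eqref{eq:Theta} in dimension $m$, to which Lemma~\ref{lem:radial}(ii) applies.

Write $x=(x',x'')\in\R^m\times\R^k$ and $|x'|=|x|\sin\vartheta$, with $0\le\vartheta\le\pi/2$. For $\omega=\omega(\vartheta)$, the equation $\mathcal N(\omega)=0$ reads
\begin{equation}\label{eq:ode}
 (JG^{p-2}\omega')'=J(\alpha\beta G^{p-2}\omega-\omega^q),\qquad J=\sin^{m-1}\vartheta\,\cos^{k-1}\vartheta.
\end{equation}
It has the solution $\omega_*=K_m\sin^{-\alpha}\vartheta$, which corresponds to $K_m|x'|^{-\alpha}$.

\smallskip\noindent
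\textit{Step 1. Solutions starting from the endpoints.}
Let $\Psi(\sigma,\cdot)$ be the inverse of $\xi\mapsto(\sigma^2+\xi^2)^{(p-2)/2}\xi$. The function $\Psi$ is continuous for $\sigma\ge0$ and smooth for $\sigma>0$. Consider \eqref{eq:ode} with $\omega(0)=\lambda^{-\alpha}$ and $\omega'(0)=0$. In terms of $h(\rho)=\lambda^\alpha\omega(\lambda\rho)$ and $\tilde G=(\lambda^2\alpha^2h^2+h'^2)^{1/2}$, this is the Volterra system
\[
 h(0)=1,\qquad h'=\Psi(\lambda\alpha h,\chi),\qquad
 \chi(\rho)=\int_0^\rho\frac{J(\lambda\tau)}{J(\lambda\rho)}\bigl(\lambda^2\alpha\beta\tilde G^{p-2}h-h^q\bigr)\dd\tau.
\]
The kernel is bounded for $\lambda\rho\le\pi/4$. So for each $\lambda>0$ the contraction principle gives a unique local solution $\omega_\lambda$, which is $C^1$ in $\lambda$.

The first term in the parentheses is at most $\lambda\beta\tilde G^{p-1}$, and the kernel tends to $(\tau/\rho)^{m-1}$ as $\lambda\to0$. Fix $R>0$. As long as $\rho\le R$ and $(h,\chi)$ stays in a fixed small neighborhood of $(\Theta,-|\Theta'|^{p-1})$, the pair $(h,\chi)$ is Lipschitz uniformly in small $\lambda$, and every limit as $\lambda\to0$ solves \eqref{eq:Theta} in dimension $m$. By uniqueness, for small $\lambda$ the solution exists on $[0,R]$, and
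\begin{equation}\label{eq:inner}
 \lambda^\alpha\omega_\lambda(\lambda\,\cdot)\to\Theta\quad\text{in }C^1([0,R])\quad\text{as }\lambda\to0.
\end{equation}

The same contraction argument at $\pi/2$ gives solutions $\hat\omega_B$ with $\hat\omega_B(\pi/2)=B$ and $\hat\omega_B'(\pi/2)=0$, which are $C^1$ in $B$. Since $\hat\omega_{K_m}=\omega_*$, they exist and are positive on $[\pi/6,\pi/2]$ for $B$ near $K_m$.

\smallskip\noindent
\textit{Step 2. The solutions $\omega_\lambda$ spiral about $\omega_*$.}
Put $s=\sin\vartheta=e^t$, $v=s^\alpha\omega$ and $\zeta=\alpha v-v_t$. With $\Pi=(\alpha^2s^2v^2+(1-s^2)\zeta^2)^{1/2}$, equation \eqref{eq:ode} becomes
\[
 (1-s^2)\bigl[(\Pi^{p-2}\zeta)_t+\beta_m\Pi^{p-2}\zeta\bigr]+s^2\Pi^{p-2}(\alpha\beta v-k\zeta)=v^q.
\]
For $t\le t_1:=-\log2$ and $(v,\zeta)$ near $(K_m,\alpha K_m)$, the coefficient of $\zeta_t$ is positive. We obtain a first-order system for $(v,\zeta)$ whose right side is smooth in $(s^2,v,\zeta)$. Because $\omega_*$ is a solution, $(K_m,\alpha K_m)$ is an equilibrium for every $s$. At $s=0$ the system is \eqref{eq:system} in dimension $m$, and the eigenvalues at the equilibrium solve
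\[
 \mu^2-\delta_m\mu+\frac{p\beta_m}{p-1}=0.
\]
Since $\delta_m^2\le|\delta_m|<\beta_m$, a root $\mu$ has $\operatorname{Im}\mu\ne0$ and $\operatorname{Re}\mu=\delta_m/2<0$. Hence there are a complex coordinate $Z$, real-linear in $(v-K_m,\zeta-\alpha K_m)$, and constants $C_2,\varepsilon>0$ such that
\begin{equation}\label{eq:Z}
 |Z_t-\mu Z|\le C_2(|Z|+e^{2t})|Z|\qquad(|Z|\le\varepsilon,\ t\le t_1).
\end{equation}
Decrease $\varepsilon$ so that $C_2\varepsilon\le|\delta_m|/4$ and $v>0$ for $|Z|\le\varepsilon$.

By Lemma~\ref{lem:radial}(ii), we can fix $R$ so that the coordinate $Z_0$ of $(R^\alpha\Theta(R),-R^{\alpha+1}\Theta'(R))$ satisfies $|Z_0|<e^{-C_2}\varepsilon$. We have $Z_0\ne0$, since an equilibrium is not reached in finite time. Let $Z_\lambda$ correspond to $\omega_\lambda$, and let $t_\lambda=\log\sin(\lambda R)$. By \eqref{eq:inner}, $Z_\lambda(t_\lambda)\to Z_0$. While $|Z_\lambda|\le\varepsilon$, \eqref{eq:Z} shows that $Z_\lambda\ne0$ and $(\log|Z_\lambda|)_t\le-|\delta_m|/4+C_2e^{2t}$. So for small $\lambda$ the solution continues up to $t_1$, with
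\[
 0<|Z_\lambda(t)|<\varepsilon e^{-|\delta_m|(t-t_\lambda)/4}\qquad(t_\lambda\le t\le t_1).
\]
Integrating $(Z_\lambda)_t/Z_\lambda$ and using \eqref{eq:Z} again, we get
\begin{equation}\label{eq:spiral}
 \log Z_\lambda(t_1)=\mu(t_1-t_\lambda)+O(1)\qquad(\lambda\to0),
\end{equation}
for a branch of the logarithm that is continuous in $\lambda$.

\smallskip\noindent
\textit{Step 3. Matching at $\vartheta=\pi/6$.}
Let $\hat Z(B)$ be the coordinate of $\hat\omega_B$ at $t_1$, so that $\hat Z(K_m)=0$. The derivative $\partial_B\hat\omega_B$ at $B=K_m$ is a nontrivial solution of the linearization of \eqref{eq:ode}, which is a regular second-order equation on $(0,\pi/2)$. Hence $\hat Z'(K_m)\ne0$. For $B$ slightly larger than $K_m$, $|\hat Z(B)|$ is therefore strictly increasing, and $\hat Z(B)$ has a bounded continuous argument. For small $\lambda$, the equation $|\hat Z(B)|=|Z_\lambda(t_1)|$ thus defines a continuous function $B(\lambda)>K_m$. By \eqref{eq:spiral}, the difference $\arg Z_\lambda(t_1)-\arg\hat Z(B(\lambda))$ is continuous and unbounded as $\lambda\to0$. It belongs to $2\pi\mathbb Z$ along a sequence $\lambda_j\to0$.

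For these values, $\omega_{\lambda_j}$ and $\hat\omega_{B(\lambda_j)}$ have the same Cauchy data at $\pi/6$. Together they form a positive solution $\omega\in C^1([0,\pi/2])$ of \eqref{eq:ode} with $\omega'(0)=\omega'(\pi/2)=0$. The corresponding $U$ is $C^1$ in $\R^n\setminus\{0\}$ and solves the equation off the subspaces $\{x'=0\}$ and $\{x''=0\}$. Since $|\nabla U|^{p-2}\nabla U$ is continuous, $U$ is a weak solution across them. Finally, $\omega(0)=\lambda_j^{-\alpha}\to\infty$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aviles} P.~Aviles, Local behavior of solutions of some elliptic equations, \emph{Comm. Math. Phys.} 108 (1987), 177--192.
\bibitem{BV} M.-F.~Bidaut-V\'eron, Local and global behavior of solutions of quasilinear equations of Emden--Fowler type, \emph{Arch. Rational Mech. Anal.} 107 (1989), 293--324.
\bibitem{BVV} M.-F.~Bidaut-V\'eron and L.~V\'eron, Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, \emph{Invent. Math.} 106 (1991), 489--539.
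\bibitem{Brock1} F.~Brock, Continuous Steiner-symmetrization, \emph{Math. Nachr.} 172 (1995), 25--48.
\bibitem{Brock2} F.~Brock, Continuous rearrangement and symmetry of solutions of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110 (2000), 157--204.
\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989), 271--297.
\bibitem{DGW} E.~N.~Dancer, Z.~Guo and J.~Wei, Non-radial singular solutions of the Lane--Emden equation in $\R^N$, \emph{Indiana Univ. Math. J.} 61 (2012), 1971--1996.
\bibitem{DiB} E.~DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 7 (1983), 827--850.
\bibitem{GS} B.~Gidas and J.~Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 34 (1981), 525--598.
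\bibitem{GV} M.~Guedda and L.~V\'eron, Local and global properties of solutions of quasilinear elliptic equations, \emph{J. Differential Equations} 76 (1988), 159--189.
\bibitem{KW} J.~L.~Kazdan and F.~W.~Warner, Scalar curvature and conformal deformation of Riemannian structure, \emph{J. Differential Geom.} 10 (1975), 113--134.
\bibitem{Lieberman} G.~M.~Lieberman, Boundary regularity for solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 12 (1988), 1203--1219.
\bibitem{LM} D.~Lin and X.-N.~Ma, Liouville type theorem for a class quasilinear $p$-Laplace type equation on the sphere, 2024.
\bibitem{Lions} P.-L.~Lions, Isolated singularities in semilinear problems, \emph{J. Differential Equations} 38 (1980), 441--450.
\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and P.~Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, \emph{Duke Math. J.} 139 (2007), 555--579.
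\bibitem{Serrin} J.~Serrin, Local behavior of solutions of quasi-linear equations, \emph{Acta Math.} 111 (1964), 247--302.
\bibitem{SZ} J.~Serrin and H.~Zou, Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities, \emph{Acta Math.} 189 (2002), 79--142.
\bibitem{Tol} P.~Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984), 126--150.
\bibitem{XYdrift} M.~Xu and H.~Yang, On the structure of isolated singularities for semilinear elliptic equations, arXiv:2608.08573.
\bibitem{XYSerrin} M.~Xu and H.~Yang, Isolated singularities of weak solutions to the Serrin-critical $p$-Laplace equation, arXiv:2610.23045.
\bibitem{XY} M.~Xu and H.~Yang, Isolated singularities of weak solutions to the quasilinear Lane-Emden equation, arXiv:2611.30803.
\bibitem{Yang} H.~Yang, Asymptotic behavior of solutions to the critical $p$-Laplace equation near isolated singularities, arXiv:2611.09440.
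\end{thebibliography}

\end{document}
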